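# The Schrödinger equation on the circle: convergence below regularity 1/3 and the exact dimension of divergence sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the Schrödinger equation on the circle converge almost everywhere to their initial data in $H^s$ for every $s>7/23$. The previous range was $s>1/3$. For $7/22\le s\le 1/2$ we show that the largest Hausdorff dimension of a divergence set is exactly $2-4s$, which settles a conjecture of Eceizabarrena and Lucà in that range. We also prove Demeter's level set conjecture for $\lambda\ge N^{7/22}$. We treat the singular set as a limsup set of anisotropic rectangles. The anisotropic ubiquity theorem gives the lower bounds, and a new arithmetic estimate controls the projection of the rectangles to the space axis.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and $e(y)=e^{2\pi iy}$. Up to a rescaling of time, the Schrödinger evolution of $f\in H^s(\mathbb T)$ is
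$$u_f(x,t)=\lim_{n\to\infty}S_nf(x,t),\qquad S_nf(x,t)=\sum_{|k|\le n}\hat f(k)e(kx+k^2t).$$
The *divergence set* $\mathcal D(f)$ consists of the points $x$ at which $\lim_{t\to0}u_f(x,t)=u_f(x,0)$ fails. Carleson's problem asks for which $s$ this set is always null. Its fractal refinement asks for the value of
$$\alpha(s)=\sup_{f\in H^s(\mathbb T)}\dim_H\mathcal D(f).$$

### Previous results

* Moyua and Vega [MV] deduced almost everywhere convergence for $s>1/3$ from Bourgain's $L^6$ inequality [Bo]. The condition $s\ge1/4$ is necessary [MV, CLS] and is conjectured to give the threshold.
* Eceizabarrena and Lucà [EL] proved $2-4s\le\alpha(s)\le 3-6s$ on $[1/4,1/2]$. They conjectured that $\alpha(s)=2-4s$.
* Demeter [De] conjectured that, for $\|a\|_{\ell^2}=1$ and $\lambda\ge N^{1/4}$,
$$\Big|\Big\{x:\ \sup_t\Big|\sum_{|n|\le N}a_ne(nx+n^2t)\Big|\ge\lambda\Big\}\Big|\le C_\varepsilon N^{1+\varepsilon}\lambda^{-4}.\tag{1}$$
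He proved this for $\lambda\ge N^{7/20}$ and gave a conditional argument for $\lambda\ge N^{1/3}$. Neither range lowers the exponent $1/3$.
* On $\mathbb T^d$ with $d\ge2$, Cen, Gao and Zhang [CGZ] and Gottlieb Fenves and Tan [GT] recently showed that the Strichartz exponent $d/(d+2)$ is the true threshold. Both leave $d=1$ open. The possibility that $1/3$ is also the threshold on the circle is discussed in [GT].

### New results

Write $X\lessapprox Y$ if $X\le C_\varepsilon N^\varepsilon Y$ for every $\varepsilon>0$.

**Theorem 1.** *Let $u(x,t)=\sum_{|n|\le N}a_ne(nx+n^2t)$ with $\|a\|_{\ell^2}\le1$. Let $\lambda>0$ and $K=N/\lambda^2$. Suppose that $|u|\ge\lambda$ on a set $W\subset\mathbb T^2$ whose points have $1/N$-separated $x$-coordinates. Then*
$$|W|\lessapprox\Psi(K):=K^2+K^{28/3}N^{-8/3}+K^{23}N^{-8}.$$

Applied to a maximal separated subset of the level set, this proves **(1) for all $\lambda\ge N^{7/22}$**. Also $\min(N,\Psi(K))\lesssim K^{23/9}$ for $K\gtrsim1$, so summing over dyadic $\lambda$ gives
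$$\big\|\sup_t|u|\big\|_{L^p(\mathbb T)}\lessapprox N^{1/2-1/p}\qquad(p\ge46/9).$$
The Dirichlet kernel shows that this power of $N$ is sharp. The estimate was known for $p\ge6$.

Let $\mathcal E(f)$ be the set of $x$ at which $S_nf(x,\cdot)$ does not converge uniformly in $t$. Clearly $\mathcal D(f)\subset\mathcal E(f)$.

**Theorem 2.** *If $0<s\le1/2$ and $f\in H^s(\mathbb T)$, then*
$$\dim_H\mathcal E(f)\le\kappa(s):=\max\Big\{2-4s,\ \frac{20-56s}{3},\ 15-46s\Big\}.$$
*Moreover:*

*(a) If $s>7/23$, then $u_f(x,t)\to f(x)$ as $t\to0$ for almost every $x$.*

*(b) If $7/22\le s\le1/2$, then $\alpha(s)=2-4s$, and the supremum is attained.*

So the threshold $d/(d+2)$, which is correct for every $d\ge2$, fails for $d=1$. We do not reach the conjectured exponent $1/4$: almost everywhere convergence for $1/4\le s\le7/23$ remains open.

Finally, let $\Sigma(f)$ be the set of $(x,t)\in\mathbb T^2$ at which $S_nf(x,t)$ diverges.

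**Theorem 3.** *For $1/4\le s<1/2$, we have $\max_{f\in H^s}\dim_H\Sigma(f)=\min\{3-6s,\ 2-3s\}$.*

### Method

Our lower bounds use the Lebesgue case of Daviaud's anisotropic ubiquity theorem [Da]. When well-distributed balls are shrunk to thin rectangles, the dimension of the limsup set is found by testing each side length as a covering scale. Here the rectangles have size $N^{-1}\times N^{-2}$. This gives Theorem 3 and the lower bound in Theorem 2(b).

Theorem 3 also illustrates the obstacle. The set $\Sigma(f)$ can have dimension at least $1$ as soon as $s\le1/3$. Counting rectangles therefore cannot pass $1/3$, and one must show that their projections to the $x$-axis overlap heavily. This is the content of Theorem 1, whose proof does not follow from [Da].

The reduction to a graph of major arc differences in §2 is Demeter's [De], following Bourgain. He also uses common neighbours in this graph. The new ingredients are Lemmas 5–7. Seen from one vertex, the times of its neighbours become exact fractions. Exact coincidences between these fractions are controlled by the large sieve, and approximate ones by a congruence for cross-ratios.

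**Notation and tools.** We write $\|y\|$ for the distance from $y$ to $\mathbb Z$, and $\nu(n)$ and $\omega(n)$ for the numbers of divisors and of distinct prime factors of $n$. We use $2^{\omega(n)}\le\nu(n)\lessapprox1$ for $n\le N^{O(1)}$. The height of a reduced fraction $a/b$ is $\max(|a|,|b|)$. The large sieve inequality states that, for $\delta$-separated points $y_i\in\mathbb T$,
$$\sum_i\Big|\sum_{|n|\le X}b_ne(ny_i)\Big|^2\lesssim(X+\delta^{-1})\sum_n|b_n|^2.$$
We also use its dual form.

## 2. Reduction to a graph

Sections 2–6 prove Theorem 1. Put $M=|W|\le N$ and write $p=(x_p,t_p)$ for points of $W$. We may assume that $N$ is large and $W\ne\emptyset$, so that $K\ge1/3$. We may also assume $K\le N^{9/23}$, since otherwise $\Psi(K)\ge N$.

**Lemma 4.** *For $\rho\ge1$, at most $O(\rho K)$ points of $W$ have $t_p$ in a given interval of length $\rho/N^2$.*

*Proof.* It suffices to treat the points with $|t_p-t_0|\le N^{-2}$. Expand
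$$u(p)=\sum_{l\ge0}\frac{(2\pi iN^2(t_p-t_0))^l}{l!}\sum_n a_n(n/N)^{2l}e(n^2t_0)e(nx_p).$$
Minkowski's inequality and the large sieve give $\sum|u(p)|^2\lesssim N$, summed over these points. ∎

Let $\mathcal K(x,t)=\sum_{n\in\mathbb Z}e^{-\pi n^2/N^2}e(nx+n^2t)$. By Dirichlet's theorem, write $t=a/q+\beta$ with $\gcd(a,q)=1$, $q\le N$ and $|\beta|\le1/(qN)$. Set $\rho_0=(1+4N^4\beta^2)^{1/2}$, so that $q\rho_0\le3N$. Poisson summation and the bound $\sqrt{2q}$ for Gauss sums give
$$|\mathcal K(x,t)|\lesssim\frac{N}{\sqrt{q\rho_0}}\sum_{b\in\mathbb Z}e^{-\pi N^2(x-b/q)^2/\rho_0^2}\lesssim\frac N{\sqrt{q\rho_0}}\,e^{-N^2\operatorname{dist}(x,\,q^{-1}\mathbb Z)^2/\rho_0^2}.$$

Choose unimodular $\epsilon_p$ with $\epsilon_pu(p)=|u(p)|$. By Cauchy–Schwarz in $n$,
$$\lambda^2M^2\le\sum_{|n|\le N}\Big|\sum_p\epsilon_pe(nx_p+n^2t_p)\Big|^2\le e^\pi\sum_{p,p'}|\mathcal K(p-p')|.$$
Discard the pairs with $|\mathcal K(p-p')|\le\lambda^2/(2e^\pi)$. The remaining pairs satisfy $q\rho_0\lesssim K^2$ and $\operatorname{dist}(x_p-x_{p'},q^{-1}\mathbb Z)\le\rho_0(\log N)/N$.

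Pigeonhole $q$ and $\rho_0$ dyadically, and let $\rho$ be $\log N$ times the upper end of the range of $\rho_0$. We obtain $Q,\rho\ge1$ and put
$$\sigma=\rho/N,\qquad\tau=\rho/N^2,\qquad R=Q\rho\lessapprox K^2,\qquad H=Q^3\tau.$$
Call $p,p'$ *neighbours*, allowing $p=p'$, if there are integers $a,b,q$ with
$$Q/2<q\le Q,\quad\gcd(a,q)=1,\quad\|x_p-x_{p'}-b/q\|\le\sigma,\quad\|t_p-t_{p'}-a/q\|\le\tau.$$
This relation is symmetric. The pigeonholing shows that the number $E$ of ordered pairs of neighbours satisfies $E\gtrapprox M^2\sqrt R/K$. Since $R\le N^{4/5}$, both $Q\sigma$ and $Q^2\tau$ are $o(1)$.

Repeatedly delete any point with fewer than $E/(2M)$ remaining neighbours. Each deletion removes fewer than $E/M$ ordered pairs, so a nonempty set $W'$ survives. Every point of $W'$ has at least
$$\Delta:=\lceil E/(2M)\rceil\gtrapprox M\sqrt R/K\tag{2}$$
neighbours in $W'$. From now on all points lie in $W'$, and $M'=|W'|$.

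Let each point select exactly $\Delta$ of its neighbours, and let $V(z)$ be the set of points that selected $z$. Then
$$\sum_{z\in W'}|U\cap V(z)|=\Delta|U|\qquad\text{for every }U\subset W'.\tag{3}$$

If $\Delta\lesssim R$, then (2) gives $M\lessapprox K^2$ and we are done. So assume that $\Delta/R$ exceeds a large absolute constant.

## 3. Stars

For each integer $d\in(Q/2,Q]$, take a grid of equal boxes on $\mathbb T^2$ with $x$-side in $[8Q\sigma,16Q\sigma]$ and $t$-side in $[8Q\tau,16Q\tau]$. A *$d$-cell* is the set of $p\in W'$ for which $(dx_p,dt_p)$ lies in a given box. By averaging over translates of the grid, we can arrange that at least half of the neighbouring pairs with denominator $d$ lie in a common $d$-cell.

To the points of a $d$-cell we can attach integers $c_p\in[0,d)$ such that, for $p,p'$ in the cell,
$$\|t_p-t_{p'}-(c_p-c_{p'})/d\|\le32\tau,\qquad\|d(x_p-x_{p'})\|\le16Q\sigma.\tag{4}$$
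Call two points of the cell *linked* if $\gcd(c_p-c_{p'},d)=1$. Neighbours with denominator $d$ in a common $d$-cell are linked. So there are at least $\Delta M'/2$ linked triples $(d,p,p')$.

Put $J=\lfloor1/(32Q\sigma)\rfloor\asymp N/R$ and
$$T_d(o)=\{p\in W':\ \|t_p-t_o-a/d\|\le34\tau\text{ for some }a\text{ coprime to }d\}.$$

**Lemma 5.** *There is a family of triples $\mathfrak s=(d,o,A)$, called stars, with at most one star for each $d$ and each $d$-cell, having the following properties. The point $o$ lies in the cell, $A$ is the set of points linked to $o$, and*
$$|A|\ge12|T_d(o)|/J,\qquad\sum_{\mathfrak s}|A|^2\gtrapprox\Delta M'.\tag{5}$$

*Proof.* Call $o$ *rich for $d$* if it is linked to at least $12|T_d(o)|/J$ points of its $d$-cell. For fixed $o$, the sets $T_d(o)$ are disjoint because $Q^2\tau=o(1)$. Hence at most $24M'^2/J\lesssim RM'$ linked triples contain a point that is not rich. So in at least $\Delta M'/4$ linked triples both points are rich.

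In each cell containing a rich point, choose a rich point $o$ whose set $A$ of linked points is largest. It remains to show that the cell contains at most $4^{\omega(d)}|A|^2$ linked ordered pairs of rich points.

For each prime $\ell\mid d$, independently choose a uniformly random subset $Z_\ell\subset\mathbb Z/\ell\mathbb Z$. Let $U_1$ be the set of rich points of the cell with $c_p\in Z_\ell$ for all $\ell$. Let $U_2$ be the set of those with $c_p\notin Z_\ell$ for all $\ell$. Every pair in $U_1\times U_2$ is linked, so $|U_1||U_2|\le|A|^2$. Each linked pair of rich points lies in $U_1\times U_2$ with probability $4^{-\omega(d)}$. Taking expectations proves the claim. ∎

## 4. Exact coincidences

Fix $z\in W'$. For each $p\in V(z)$ choose $r_p\in\mathbb Q/\mathbb Z$, with reduced denominator $q_p\le Q$, such that
$$\|t_p-t_z-r_p\|\le\tau.$$
For $m\ge1$ and $\theta\in\mathbb T$, put
$$Y(m,\theta)=\{p\in V(z):mr_p=\theta\}.$$
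Given a star $\mathfrak s=(d,o,A)$, we call the sets $Y=Y(d,\theta)$ *classes*, and we define
$$G(z,\mathfrak s,Y)=\Big(|A\cap Y|-\frac3J|T_d(o)\cap Y|\Big)_+.$$

**Lemma 6.** *For every $z\in W'$,*
$$\sum_{\mathfrak s}\sum_YG(z,\mathfrak s,Y)^2\lessapprox R\,|V(z)|.$$

*Proof.* For $U\subset W'$ write $\widehat U(h)=\sum_{p\in U}e(hx_p)$.

*Step 1: packets.* For $q\le Q$, $g\mid q$ and $\phi\in\mathbb T$, define the packet
$$P(q,g,\phi)=\{p\in V(z):q_p=q,\ gr_p=\phi\}.$$
Each $p$ belongs to $\nu(q_p)$ packets, so $\sum_P|P|\lessapprox|V(z)|$.

We claim that $Y(m,\theta)$ is a disjoint union of at most $\nu(m)$ packets. Split it according to the value of $g=\gcd(q_p,m)$. The reduced denominator of $\theta=mr_p$ is $q_p/g$, so $q_p=q$ is determined by $g$ and $\theta$. The element $gr_p$ has denominator $q/g$, which is coprime to $m/g$. So the equation $(m/g)(gr_p)=\theta$ determines $gr_p=\phi$. Conversely, every point of this packet $P(q,g,\phi)$ lies in $Y(m,\theta)$. This proves the claim.

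It follows that, for all $m$ and $h$,
$$\sum_\theta|\widehat{Y(m,\theta)}(h)|^2\le\nu(m)\sum_P|\widehat P(h)|^2.$$
The family of packets on the right does not depend on $m$. A nonzero integer $h$ with $|h|\le N$ has $\lessapprox1$ representations $h=dj$, and $QJ\le N$. The dual large sieve and the separation of the $x_p$ therefore give
$$\sum_{Q/2<d\le Q}\ \sum_{m\mid d}\ \sum_{0<|j|<J}\ \sum_\theta|\widehat{Y(m,\theta)}(dj)|^2\lessapprox\sum_P\sum_{|h|\le N}|\widehat P(h)|^2\lessapprox N|V(z)|.\tag{6}$$

*Step 2: one star and one class.* Let $Y=Y(d,\theta)$ meet $A$; otherwise $G=0$. The $r_p$ with $p\in Y$ differ by multiples of $1/d$. So by (4) there is a single real number $\eta$ with $|\eta|\le33\tau$ such that
$$t_z+r_p-t_o=\gamma_p/d+\eta\pmod1,\qquad\gamma_p\in\mathbb Z/d\mathbb Z,$$
for all $p\in Y$. If $p\in A\cap Y$, then $\gamma_p=c_p-c_o$ is a unit. If $p\in Y$ and $\gamma_p$ is a unit, then $p\in T_d(o)$. For $k\mid d$,
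$$\{p\in Y:k\mid\gamma_p\}=Y(d/k,\theta_k),\qquad\theta_k=(d/k)(t_o-t_z+\eta).$$

The Fejér kernel $F(y)=\sum_{|j|<J}(1-|j|/J)e(jy)$ is nonnegative, and it is at least $J/3$ when $\|y\|\le16Q\sigma$. Hence
$$|A\cap Y|\le\frac3J\sum_{p\in Y,\ \gcd(\gamma_p,d)=1}F\big(d(x_p-x_o)\big).$$
The frequency $j=0$ contributes at most $3|T_d(o)\cap Y|/J$. In the other frequencies we remove the coprimality condition by Möbius inversion. This gives
$$G(z,\mathfrak s,Y)\le\frac3J\sum_{k\mid d}\Big|\sum_{0<|j|<J}\Big(1-\frac{|j|}J\Big)\widehat{Y(d/k,\theta_k)}(dj)\,e(-jdx_o)\Big|.\tag{7}$$

*Step 3: summation.* Square (7) and apply Cauchy–Schwarz in $k$. Fix $d$, $k$ and the value of $\theta_k$. These determine $\theta=k\theta_k$, and they determine $dt_o$ up to $33Q\tau$. So the stars that occur have their boxes in $O(1)$ rows of the grid.

There is at most one star per box, so their points $dx_o$ split into $O(1)$ families that are $8Q\sigma$-separated. By the large sieve, the total contribution of these stars is
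$$\lessapprox J^{-1}\sum_{0<|j|<J}|\widehat{Y(d/k,\theta_k)}(dj)|^2.$$
Sum over $d$, $k$ and $\theta_k$ using (6), and recall that $N/J\asymp R$. ∎

## 5. Approximate coincidences

Fix a small $\varepsilon>0$. The next lemma will limit the number of points $z$ from which four given points of a star appear in different classes.

**Lemma 7.** *Let $m\le Q$, $g\mid m$ and $L\ge1$. Let $n_1,\dots,n_4$ be integers with $\gcd(n_i-n_j,m)\le N^\varepsilon$ for $i\ne j$. Consider the quadruples of reduced fractions $r_i=a_i/q_i\in\mathbb Q$ such that:*

1. *$q_i\le Q$ and $\gcd(q_i,m)=g$ for each $i$;*
2. *the numbers $\xi_i=mr_i-n_i$ are distinct and differ by at most $66m\tau$;*
3. *the cross-ratio $\dfrac{(\xi_1-\xi_2)(\xi_3-\xi_4)}{(\xi_1-\xi_3)(\xi_2-\xi_4)}$ has height greater than $L$.*

*Then $r_1\bmod1$ takes at most $N^{O(\varepsilon)}(H^2/L+H^4/Q)$ values.*

*Proof.* Put $m'=m/g$, and write $q_i=gwv_i$ with $\gcd(v_1,v_2,v_3,v_4)=1$. Then $w$ and all the $v_i$ are coprime to $m'$. Fix $w\le Q$.

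We have $\xi_i=y_i/(wv_i)$ with $y_i=m'a_i-n_iwv_i$. The integers
$$h_{ij}=y_iv_j-y_jv_i=wv_iv_j(\xi_i-\xi_j)\qquad(i\ne j)$$
satisfy
$$0<|h_{ij}|\le X:=\frac{66Hm}{Qg^2w},\qquad h_{ij}\equiv(n_j-n_i)wv_iv_j\pmod{m'}.\tag{8}$$

*Counting the $h_{ij}$.* Let
$$\mathbf h=(h_{12}h_{34},\ h_{13}h_{24}),\qquad\mathbf n=\big((n_2-n_1)(n_4-n_3),\ (n_3-n_1)(n_4-n_2)\big).$$
By (8), $\mathbf h\equiv w^2v_1v_2v_3v_4\,\mathbf n\pmod{m'}$. So $\mathbf h$ lies in the fixed lattice $\mathbb Z\mathbf n+m'\mathbb Z^2$, whose covolume is at least $m'$. It also lies in the square $[-X^2,X^2]^2$, and the ratio of its coordinates is the cross-ratio.

If the square contains two independent lattice vectors, it contains $O(X^4/m')$ lattice points. Otherwise its lattice points lie on one line through the origin, and condition 3 leaves $O(X^2/L)$ possibilities for $\mathbf h$.

The Plücker identity
$$h_{12}h_{34}-h_{13}h_{24}+h_{14}h_{23}=0$$
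shows that $\mathbf h$ determines all three of these nonzero products. By the divisor bound, there are $\lessapprox X^2/L+X^4/m'$ choices for the whole family $(h_{ij})$.

*Counting the $v_i$.* Let
$$m''=m'/\gcd\big(m',(n_1-n_2)(n_1-n_3)(n_2-n_3)\big)\ge m'N^{-3\varepsilon}.$$
By (8), the $h_{ij}$ determine the units $v_1v_2$, $v_1v_3$ and $v_2v_3$ modulo $m''$. So they determine $v_1^2$ modulo $m''$. A unit has at most $2^{\omega(m'')+1}$ square roots, and $v_1\bmod m''$ then determines $v_2\bmod m''$.

Since $v_i\le Q/g$, there are at most $N^{O(\varepsilon)}(Q/m)^2$ choices of $(v_1,v_2)$. The identities $h_{12}v_i=h_{1i}v_2-h_{2i}v_1$ then determine $v_3$ and $v_4$.

*Counting $a_1$.* The congruences $y_1v_j\equiv h_{1j}\pmod{v_1}$ for $j=2,3,4$ determine $y_1\bmod v_1$, because $\gcd(v_1,\dots,v_4)=1$. Since $m'a_1\equiv y_1\pmod{v_1}$, they determine $a_1\bmod v_1$. This leaves at most $gw$ choices of $a_1\bmod q_1$.

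Up to a factor $N^{O(\varepsilon)}$, the total is at most
$$\sum_{w\le Q}gw\frac{Q^2}{m^2}\Big(\frac{X^2}L+\frac{gX^4}m\Big)\lesssim\sum_{w\le Q}\Big(\frac{H^2}{Lw}+\frac{H^4m}{Q^2w^3}\Big)\lessapprox\frac{H^2}L+\frac{H^4}Q.\qquad∎$$

## 6. Proof of Theorem 1

Set
$$L=\max(1,K^{11}N^{-4})^{1/3},\qquad D=\lceil N^{3\varepsilon}L^2\rceil.$$
Given a star $\mathfrak s=(d,o,A)$ and a point $z$, call the $D$ classes with the largest values of $|A\cap Y|$ *principal*. If there are fewer than $D$ nonempty classes, all are principal. Let $B_z$ be the set of points of $A\cap V(z)$ outside the principal classes. Call $z$ *bad* for $\mathfrak s$ if $|B_z|>|A\cap V(z)|/8$.

### Case 1: every star satisfies $\sum_{z\text{ bad}}|B_z|\le\Delta|A|/8$

By (3), we then have $\sum_z|B_z|\le\Delta|A|/4$. By (3) and (5),
$$\sum_z\sum_Y\frac3J|T_d(o)\cap Y|\le\Delta|A|/4.$$
Since $\sum_z\sum_Y|A\cap Y|=\Delta|A|$, it follows that
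$$\sum_z\sum_{Y\text{ principal}}G(z,\mathfrak s,Y)\ge\Delta|A|/2.$$
Cauchy–Schwarz gives $\Delta^2|A|^2\le4MD\sum_z\sum_YG^2$. Sum over the stars, using (5), Lemma 6 and (3):
$$\Delta^3M'\lessapprox MDR\sum_z|V(z)|=MDR\,\Delta M'.$$
Thus $\Delta^2\lessapprox MDR$, and (2) yields
$$M\lessapprox DK^2\lesssim N^{3\varepsilon}L^2K^2.\tag{9}$$

### Case 2: some star satisfies $\sum_{z\text{ bad}}|B_z|>\Delta|A|/8$

Fix this star. By Hölder's inequality,
$$\sum_{z\text{ bad}}|B_z|^4\gtrsim\Delta^4|A|^4/M^3.\tag{10}$$

Call $(p_1,\dots,p_4)\in(A\cap V(z))^4$ *generic for $z$* if, for some factorization $d=km$ and some $g\mid m$, the integers $n_i=\lfloor c_{p_i}/k\rfloor$ and suitable lifts of the $r_{p_i}$ to $\mathbb Q$ satisfy all the hypotheses of Lemma 7.

The $n_i$ depend only on the quadruple and on $k$, not on $z$. Also $t_z$ is within $\tau$ of $t_{p_1}-r_{p_1}$. So by Lemmas 7 and 4, a given quadruple is generic for at most
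$$Z=N^{O(\varepsilon)}\rho K\,(H^2/L+H^4/Q)\tag{11}$$
points $z$.

**Claim.** *If $z$ is bad, at least $N^{-8\varepsilon}|B_z|^4$ quadruples are generic for $z$.*

Choose $B'\subset B_z$ on which $\gcd(q_p,d)$ is constant, with $|B'|\ge|B_z|/\nu(d)$. We next use the standard maximality argument for finding a spread subset. Choose $k\mid d$ and $c\in[0,k)$ to maximize
$$k^\varepsilon\,\#\{p\in B':c_p\equiv c\pmod k\},$$
and let $B''$ be the set counted at the maximum. Comparison with $k=1$ gives $|B''|\ge Q^{-\varepsilon}|B'|\ge8N^{-2\varepsilon}|B_z|$.

Put $m=d/k$ and $n_p=\lfloor c_p/k\rfloor=(c_p-c)/k$. On $B''$ the number $g=\gcd(q_p,m)$ is constant. By maximality, for each $l\mid m$, any residue class modulo $l$ contains $n_p$ for at most $l^{-\varepsilon}|B''|$ points $p\in B''$. Hence the proportion of pairs in $B''$ with $\gcd(n_p-n_{p'},m)>N^\varepsilon$ is at most $\nu(m)N^{-\varepsilon^2}=o(1)$.

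Let $\zeta\in\mathbb R$ represent $t_o-t_z+(c-c_o)/d$. By (4), each $r_p$ with $p\in B''$ has a lift within $33\tau$ of $\zeta+n_p/m$. With these lifts, the numbers $\xi_p=mr_p-n_p$ differ by at most $66m\tau$.

Points with the same $\xi_p$ lie in the same class. A class that is not principal contains at most
$$|A\cap V(z)|/D\le8|B_z|/D\le N^{-\varepsilon}L^{-2}|B''|$$
points of $A$. So each value of $\xi_p$ is taken on a proportion at most $N^{-\varepsilon}L^{-2}$ of $B''$.

Given three distinct values $\xi_1,\xi_2,\xi_3$, the cross-ratio determines $\xi_4$. There are $O(L^2)$ rationals of height at most $L$. So only a proportion $O(N^{-\varepsilon})$ of the quadruples in $B''$ fail condition 2 or 3 of Lemma 7. Thus at least half of the quadruples in $B''$ are generic, which proves the claim.

Now count the pairs consisting of a bad $z$ and a quadruple that is generic for it. The claim, (10) and (11) give $\Delta^4\lesssim N^{8\varepsilon}M^3Z$. We have
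$$\rho H^2=\frac{Q^6\rho^3}{N^4}\le\frac{R^6}{N^4},\qquad\frac{\rho H^4}Q=\frac{Q^{11}\rho^5}{N^8}\le\frac{R^{11}}{N^8}.$$
Using (2) and then $R\lessapprox K^2$, we obtain
$$M\le N^{O(\varepsilon)}\frac{K^5}{R^2}\Big(\frac{R^6}{LN^4}+\frac{R^{11}}{N^8}\Big)\le N^{O(\varepsilon)}\Big(\frac{K^{13}}{LN^4}+\frac{K^{23}}{N^8}\Big).\tag{12}$$

By the choice of $L$,
$$\frac{K^{13}}{LN^4}\le L^2K^2\le K^2+K^{28/3}N^{-8/3}.$$
So both (9) and (12) give $M\le N^{O(\varepsilon)}\Psi(K)$. Since $\varepsilon$ is arbitrary, Theorem 1 follows. ∎

## 7. Upper bounds for the exceptional sets

Let $f\in H^s$ and $\varepsilon>0$. We use the Rademacher–Menshov decomposition. For $N$ a power of $2$, and for each dyadic subinterval $I\subset(N/2,N]$ of length at least $1$, put
$$u_I=\sum_{|k|\in I}\hat f(k)e(kx+k^2t),\qquad K_I=N^{1+2\varepsilon}\sum_{|k|\in I}|\hat f(k)|^2.$$
Within each of the $O(\log N)$ generations of intervals, $\sum_IK_I\lesssim N^{1-2s+2\varepsilon}$. Let
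$$E_N=\bigcup_I\{x:\sup_t|u_I(x,t)|\ge N^{-\varepsilon}\}.$$

Apply Theorem 1 to each nonzero $u_I$, after normalization, and to a maximal $1/N$-separated subset of its level set. Since $\Psi$ is superadditive, $E_N$ is covered by
$$\lessapprox\sum_I\Psi(K_I)\lesssim N^{\kappa(s)+O(\varepsilon)}$$
intervals of length $2/N$. Hence $\dim_H\limsup E_N\le\kappa(s)+O(\varepsilon)$.

Every initial segment of $(N/2,N]$ is a disjoint union of $O(\log N)$ intervals $I$, and $\sum_NN^{-\varepsilon}\log N$ converges over dyadic $N$. So $S_nf(x,\cdot)$ converges uniformly whenever $x\notin\limsup E_N$. Letting $\varepsilon\to0$ gives $\dim_H\mathcal E(f)\le\kappa(s)$.

For $s>7/23$ we have $\kappa(s)<1$, so $\mathcal E(f)$ is null. The limit $u_f(x,0)$ equals $f(x)$ almost everywhere, because the partial sums converge to $f$ in $L^2$. This proves Theorem 2(a). For $7/22\le s\le1/2$ we have $\kappa(s)=2-4s$. This gives the upper bound in (b), and all of (b) when $s=1/2$.

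For Theorem 3, let $u$ be as in Theorem 1 and tile $\mathbb T^2$ by $N^{-1}\times N^{-2}$ rectangles $\Box$. The standard sampling inequality for trigonometric polynomials and Bourgain's estimate $\|u\|_{L^6(\mathbb T^2)}\lessapprox1$ [Bo] give
$$\sum_\Box\sup_\Box|u|^6\lesssim N^3\|u\|_6^6\lessapprox N^3.$$
So $\{|u|\ge\lambda\}$ meets $\lessapprox K^3$ rectangles.

The argument above now places $\Sigma(f)$ in a limsup set whose $N$-th stage consists of $N^{3-6s+O(\varepsilon)}$ rectangles. Each rectangle can be covered by one square of side $N^{-1}$, or by $N$ squares of side $N^{-2}$. These two covers give
$$\dim_H\Sigma(f)\le\min\{3-6s,\ 2-3s\}.$$

## 8. Lower bounds by anisotropic ubiquity

We use the main theorem of [Da] for Lebesgue measure. This case goes back to Wang, Wu and Xu [WWX], and in dimension one to Jaffard.

**Ubiquity theorem.** *Let $B(y_n,r_n)\subset[0,1]^\ell$ be balls for the sup norm, with $r_n\to0$, whose limsup set has full Lebesgue measure. If $1\le\tau_1\le\dots\le\tau_\ell$, then*
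$$\dim_H\limsup_n\Big(y_n+\prod_{i=1}^\ell[0,r_n^{\tau_i}]\Big)\ge\min_{1\le k\le\ell}\frac{\ell+\sum_{i\le k}(\tau_k-\tau_i)}{\tau_k}.$$

Fix $1/4\le s<1/2$. As in known counterexamples for Schrödinger maximal estimates (compare [CLS, CGZ, GT]), we place the frequencies in shifted arithmetic progressions. Let
$$m_j=3^{j!},\qquad N_j=\big\lceil(200^jm_j^2)^{1/(1-2s)}\big\rceil,$$
$$\Omega_j=\{k\in(N_j,2N_j]:k\equiv m_j+1\pmod{m_j^2}\}.$$
Then $m_j^2=N_j^{1-2s+o(1)}$ and $|\Omega_j|\asymp N_j/m_j^2$. Define
$$f=\sum_jf_j,\qquad f_j(x)=\frac{10^j}{|\Omega_j|}\sum_{k\in\Omega_j}e(kx),$$
and let $u_j$ be the evolution of $f_j$. The frequency ranges are disjoint and $\|f_j\|_{H^s}^2\lesssim2^{-j}$, so $f\in H^s$.

Consider the points
$$(x,t)=\Big(\frac b{m_j^2}-\frac{2(m_j+1)a}{m_j^4},\ \frac a{m_j^4}\Big),\qquad a,b\in\mathbb Z.\tag{13}$$
At each of them, $kx+k^2t\bmod1$ is the same for all $k\in\Omega_j$. Therefore
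$$|u_j|\ge10^j/2\quad\text{on}\quad(x,t)+\Big[0,\frac1{100N_j}\Big]\times\Big[0,\frac1{100N_j^2}\Big].\tag{14}$$

### The lower bound in Theorem 3

In (13) we have $x+2t=(bm_j-2a)/m_j^3$. As $a$ runs over any $m_j$ consecutive integers, $2a$ takes every residue modulo $m_j$. So the balls of radius $3m_j^{-3}$ around the points (13) cover the plane. Those contained in $[0,1]^2$, taken over all $j$, have a limsup set that contains $(0,1)^2$.

Take $\tau_1>2/(3-6s)$ and $\tau_2=2\tau_1$; note that $\tau_1>1$. For large $j$ the shrunken rectangles lie inside those in (14). On their limsup set the blocks $u_j$ are unbounded, so the series diverges. The ubiquity theorem gives
$$\dim_H\Sigma(f)\ge\min\Big\{\frac2{\tau_1},\ \frac{2+\tau_1}{2\tau_1}\Big\}.$$
Letting $\tau_1\downarrow2/(3-6s)$ gives $\min\{3-6s,\,2-3s\}$. This proves Theorem 3. ∎

### The lower bound in Theorem 2(b)

Let $\mathcal T_j=\{a/m_j^4:1\le a\le m_j^2\}\subset(0,m_j^{-2}]$. Since $2(m_j+1)$ is coprime to $m_j$, every $x\in m_j^{-4}\mathbb Z$ occurs in (13) with some $t\in\mathcal T_j$.

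Apply the ubiquity theorem with $\ell=1$ to the balls of radius $m_j^{-4}$ around these points $x$, with any $\tau_1>1/(2-4s)$. By (14), the set
$$\Gamma=\Big\{x:\ \max_{t\in\mathcal T_j}|u_j(x,t)|\ge10^j/2\text{ for infinitely many }j\Big\}$$
has dimension at least $2-4s$.

It remains to control the other blocks. Let $O_i$ be the set of $x$ such that $|u_i(x,t)|\ge2^{-i}$ for some $t\in\bigcup_{j<i}\mathcal T_j$. There are $N_i^{o(1)}$ such times. For each of them, the large sieve shows that the corresponding set of $x$ is covered by
$$O\big(4^iN_i\|f_i\|_2^2\big)=N_i^{1-2s+o(1)}$$
intervals of length $2/N_i$. Thus $\dim_H\limsup O_i\le1-2s$.

For each fixed $t$, the sums $S_nf(x,t)$ converge outside a set of dimension at most $1-2s$ [EL, Appendix A]. Remove from $\Gamma$ these sets for the countably many $t\in\{0\}\cup\bigcup_j\mathcal T_j$, and also remove $\limsup O_i$. Since $1-2s<2-4s$, the remaining set still has dimension at least $2-4s$.

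For each remaining $x$ there are infinitely many $j$, and times $t_j\in\mathcal T_j$, such that
$$|u_f(x,t_j)|\ge\frac{10^j}2-\sum_{i<j}10^i-\sum_{i>j}2^{-i}.$$
The right side tends to infinity, while $t_j\to0$ and $u_f(x,0)$ is finite. Hence $\dim_H\mathcal D(f)\ge2-4s$. This recovers the lower bound of [EL] with a single datum and completes the proof of Theorem 2. ∎
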